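\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\nm}[1]{\Vert #1\Vert}
\newcommand{\pv}[1]{\vert #1\vert_V}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[Attractive Bosons up to the Gross--Pitaevskii Scaling]{Uniform in Time Dynamics of Attractive Bosons and a Derivation of the Focusing Gross--Pitaevskii Equation in $\rr^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bosons in $\rr^3$ with pair potential $N^{3\beta-1}v(N^\beta x)$, where $v\in C_c^\infty$ may have either sign. J.~Chong proved a Fock space approximation of the dynamics for $\beta<\frac12$ and small data, with error $N^{-\frac12+\beta(1+\varepsilon)}$ on bounded time intervals. We obtain the error $N^{-\frac12}\log N$ for every $0<\beta\le1$. The estimate holds for large data before the blow-up time of the limiting nonlinear Schr\"odinger equation (NLS), and it is uniform in time when the NLS solution scatters. No further condition on $v$ is needed for $\beta<1$. For $\beta=1$ we assume that the five-body Hamiltonian is coercive, which allows all repulsive potentials as well as purely attractive ones of moderate strength. Coherent states are admissible initial data. As an application, we derive the focusing NLS from factorized $N$-body states for all $0<\beta\le1$. This includes the Gross--Pitaevskii equation with negative scattering length.
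\end{abstract}

\maketitle

\section{Introduction}

A cold dilute Bose gas feels the interaction between its atoms mainly through the scattering length. For some species, such as ${}^7$Li, this length is negative. A condensate of such atoms is metastable: the atoms could lower their energy by forming a dense cluster, but they rarely meet in sufficient numbers to do so. Such condensates are modeled by the focusing Gross--Pitaevskii equation.

The microscopic model is the equation $i\partial_t\Psi_N=H_N\Psi_N$, where for any number $n$ of particles
\begin{equation}
H_n=-\sum_{j=1}^n\Delta_{x_j}+\sum_{i<j}^nV(x_i-x_j),\qquad V(x)=N^{3\beta-1}v(N^\beta x).
\end{equation}
The Gross--Pitaevskii scaling is $\beta=1$. For $v\ge0$ the limiting equation was derived by Erd\H{o}s, Schlein and Yau \cite{ESY}. Jeblick and Pickl \cite{JP} allowed a small attractive part, chosen so that the system remains stable. If $\int v<0$, however, product states concentrated at the scale $N^{-\beta}$ have energy below $-cN^{1+3\beta}$, and conservation of energy gives no useful control of the kinetic energy. In dimensions one and two the focusing problem has been treated for wide ranges of scalings \cite{NN2,BDN,Rei}. In dimension three, the derivations of the focusing NLS known to us are those of Pickl \cite{Pickl} for $\beta<\frac16$, and of Nam and Napi\'orkowski \cite{NN} and Chong \cite{Chong} for $\beta<\frac13$.

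In this article we reach $\beta=1$, and we approximate the state in norm. The only property of the many-body evolution that we use is unitarity. We construct a state which solves the Schr\"odinger equation up to an error that is small in $L^1_tL^2$. Its construction involves $H_n$ only for $n\le5$, so the collapse of large clusters never enters the argument.

\section{Earlier Results and Main Statements}

\subsection{Background and Earlier Results}

Let $\mathcal F$ be the bosonic Fock space over $L^2(\rr^3)$, with vacuum $\Omega$, operators $a_x^*,a_x$ and number operator $\cN$. We put $a^*(u)=\int u\,a_x^*$ and $a(u)=\int\bar u\,a_x$. The Fock Hamiltonian is the self-adjoint operator $\mathcal H=\bigoplus_nH_n$. The Weyl operator $W(u)=e^{a^*(u)-a(u)}$ satisfies $W(u)^*a_xW(u)=a_x+u(x)$.

A norm without a subscript is an $L^2$ or Fock norm, and $\Delta$ is the Laplacian in all variables. Functions of $(x,y)$ are identified with integral operators. Their juxtaposition denotes composition, except that $V$, $f$ and $w$ (defined below) always act by multiplication, with argument $x-y$.

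For $s\in L^2(\rr^{3n})$ define
\begin{equation}\label{bracket}
[s]=\frac1{n!}\int s(x_1,\dots,x_n)\,a^*_{x_1}\cdots a^*_{x_n},\qquad\text{so that}\qquad\nm{[s]\xi}\le\nm s\,\nm{(\cN+n)^{n/2}\xi}.
\end{equation}
If $\kappa\in L^2(\rr^6)$ is symmetric and $\nm\kappa_\op<1$, the squeezed vector $\Omega_\kappa=e^{[\kappa]}\Omega$ satisfies $\nm{\Omega_\kappa}^2=\det(1-\kappa\bar\kappa)^{-1/2}$. Since $z^{\cN}\Omega_\kappa=\Omega_{z^2\kappa}$, on each convex set $\{\nm\kappa_\op\le1-c,\ \nm\kappa\le C\}$ we have
\begin{equation}\label{gauss}
\nm{(\cN+1)^j\Omega_\kappa}\le C_j,\qquad\nm{\Omega_\kappa-\Omega_{\kappa'}}\le C'\nm{\kappa-\kappa'}.
\end{equation}

Given a real even potential $U$ and a function $\phi$, set
\begin{gather*}
h(x,y)=(U*|\phi|^2)(x)\delta(x-y)+U(x-y)\phi(x)\bar\phi(y),\qquad m(x,y)=U(x-y)\phi(x)\phi(y),\\
P(\kappa)=h\kappa+\kappa h^T+\kappa\bar m\kappa.
\end{gather*}
The effective equations for the condensate and the pair excitations are
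\begin{subequations}\label{system}
\begin{align}
i\partial_t\phi&=-\Delta\phi+(U*|\phi|^2)\phi,&\phi(0)&=\phi_0,\label{hartree}\\
i\partial_t\kappa&=-\Delta\kappa+m+P(\kappa),&\kappa(0)&=\kappa_0.\label{riccati}
\end{align}
\end{subequations}
With a real phase $\theta_N(t)$, the states to be compared are
\begin{equation}\label{states}
\psi_{\rm exact}=e^{-it\mathcal H}W(\sqrt N\phi_0)\frac{\Omega_{\kappa_0}}{\nm{\Omega_{\kappa_0}}},\qquad
\psi_{\rm approx}=e^{i\theta_N(t)}W(\sqrt N\phi(t))\frac{\Omega_{\kappa(t)}}{\nm{\Omega_{\kappa(t)}}}.
\end{equation}
The choice $\kappa_0=0$ gives a coherent state. This ansatz goes back to Wu \cite{Wu} and to Grillakis, Machedon and Margetis \cite{GMM}. For $U=NV$, \eqref{system} is the uncoupled system of \cite{GM1,Kuz,Chong}, written in the variable $\kappa=\operatorname{sh}(k)\operatorname{ch}(k)^{-1}$ up to sign conventions. The result we improve is the following.

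\begin{theorem}[Chong \cite{Chong}]
Let $v\in C_c^\infty(\rr^3)$ be radial, $U=NV$, $\kappa_0=0$, $\varepsilon>0$ and $0<\beta<\frac1{2(1+\varepsilon)}$. Let $\phi_0\in W^{l,1}$, with $l$ large, be normalized in $L^2$ and small in $\dot H^{1/2}$. Then on each bounded time interval and for large $N$,
\[
\nm{\psi_{\rm exact}-\psi_{\rm approx}}\lesssim N^{-\frac12+\beta(1+\varepsilon)}.
\]
\end{theorem}

More is known for $v\ge0$. Norm approximations for all $\beta<1$ appear in \cite{BCS,BNNS,CZ}, with bounds that grow in time and degenerate as $\beta\to1$. Caraci, Oldenburg and Schlein \cite{COS} treated $\beta=1$ with error $Ce^{ce^{ct}}N^{-1/8}$, for data that already carry the short-scale correlations. They leave open whether an explicit rate is possible for uncorrelated data. In the mean-field regime, a uniform in time approximation was proved by Nam, Rademacher and Soffer \cite{NRS}.

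\subsection{Main Statements}

Throughout, $v\in C_c^\infty(\rr^3)$ is real and even. When $\beta=1$, and only then, we assume that for some $c>0$
\begin{equation}\label{H}
-\Delta+\sum_{1\le i<j\le5}v(x_i-x_j)\ge c\,(-\Delta)\qquad\text{on }L^2(\rr^{15}).\tag{H}
\end{equation}
Let $f=1-w$, with $w\in\dot H^1(\rr^3)$, solve $(-2\Delta+V)f=0$; see Section \ref{sec-scat}. Following \cite{BdOS,BCS}, we use in \eqref{system} the renormalized potential
\begin{equation}\label{U}
U=NVf.
\end{equation}
Put $g=\int v$ if $\beta<1$. If $\beta=1$, put $g=\int U=8\pi\mathfrak a$, where $\mathfrak a$ is the scattering length of $v$. The limiting equation is
\begin{equation}\label{NLS}
i\partial_t\varphi=-\Delta\varphi+g|\varphi|^2\varphi,\qquad\varphi(0)=\phi_0.
\end{equation}

\begin{theorem}\label{main}
Let $0<\beta\le1$, and assume \eqref{H} if $\beta=1$. Let $\phi_0\in H^6\cap W^{4,1}(\rr^3)$ with $\nm{\phi_0}=1$, and let $\kappa_0$ be a symmetric Schwartz kernel with $\nm{\kappa_0}_\op<1$. Let $I=[0,t_*)$, $t_*\le\infty$, be an interval on which the solution of \eqref{NLS} exists and satisfies
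\begin{equation}\label{S}
\int_I\nm{\varphi(t)}_{L^\infty}^2\,dt<\infty.
\end{equation}
Then there are $C$ and $N_0$ such that for $N\ge N_0$ the system \eqref{system}, with $U$ given by \eqref{U}, has a solution on $I$, and for a suitable phase $\theta_N$
\begin{equation}
\sup_{t\in I}\nm{\psi_{\rm exact}(t)-\psi_{\rm approx}(t)}\le C\,\frac{\log N}{\sqrt N}.
\end{equation}
\end{theorem}

\begin{remark}
Condition \eqref{H} holds if $-\Delta+\lambda v\ge0$ on $\rr^3$ for some $\lambda>\frac54$. Indeed, the momentum conjugate to $x_i-x_j$ is $\frac12(p_i-p_j)$, and $\sum_{i<j}|\frac12(p_i-p_j)|^2\le\frac54\sum_j|p_j|^2$. By the sharp Sobolev inequality, it is enough that the negative part of $v$ satisfy $\nm{v_-}_{L^{3/2}}\le4$. Since $8\pi\mathfrak a\le\int v$, every such $v$ with $\int v<0$ has negative scattering length. We do not claim that \eqref{H} is necessary.
\end{remark}

\begin{remark}
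Condition \eqref{S} holds whenever $t_*$ is smaller than the maximal existence time. It holds with $t_*=\infty$ if $\varphi$ is global and scatters in $H^1$, because then $\varphi\in L^2_tW^{1,6}_x$. This covers all data when $g\ge0$ \cite{GV}, data that are small in $\dot H^{1/2}$, and data in the scattering region below the ground state when $g<0$ \cite{DHR}.
\end{remark}

\begin{remark}
For $v\ge0$ and $\beta=1$, the theorem improves both the rate and the time dependence of \cite{COS}, and it applies to uncorrelated data. On the other hand, \cite{BNNS,COS} allow initial fluctuations that are not quasi-free, which we do not consider.
\end{remark}

The second result concerns a fixed number of particles.

\begin{theorem}[Factorized initial data]\label{derivation}
Under the assumptions of Theorem \ref{main}, let $\gamma_N^{(1)}(t)$ be the one-particle density of $\Psi_N(t)=e^{-itH_N}\phi_0^{\otimes N}$. Then for $N\ge N_0$
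\[
\sup_{t\in I}\Tr\Big|\gamma_N^{(1)}(t)-|\varphi(t)\rangle\langle\varphi(t)|\Big|\le C\big(N^{-\frac14}\log N+\varepsilon_N\big),
\]
where $\varepsilon_N=N^{-2\beta}+N^{\beta-1}$ for $\beta<1$, and $\varepsilon_N=N^{-2}$ for $\beta=1$.
\end{theorem}

The proof replaces $\Omega_\kappa$ by a truncation of $\exp([s_2]+\dots+[s_5])\Omega$. This is the coupled-cluster ansatz of many-body physics; see \cite{CAS} for bosons. The need for cubic corrections at $\beta=1$ is known from \cite{COS}, where they are implemented by a unitary operator. Here the exponent contains only creation operators, so the error reduces to finitely many explicit kernels. We obtain $s_3,s_4,s_5$ from the resolvents of $H_3,H_4,H_5$. Leaving the $n$-particle kernel uncorrected costs $N^{(5-n)/2}$ in our estimates, which is why we stop after $n=5$.

From now on $N$ is large and $L=\log N$. Implicit constants are independent of $N$ and of $t\in I$. A dot denotes $\partial_t$.

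\section{Estimates for the Hartree Equation}

\subsection{The Renormalized Potential}\label{sec-scat}

We have $\nm V_{L^1}\lesssim N^{-1}$, $\nm V_{L^\infty}\lesssim N^2$ and $\nm V_{L^{3/2}}\lesssim N^{\beta-1}$. For a pair $\alpha=\{i,j\}$ write $V_\alpha=V(x_i-x_j)$. Then
\begin{equation}\label{coercive}
\nm{|V_\alpha|^{1/2}u}^2\lesssim N^{\beta-1}\nm{\nabla_ju}^2\quad(j\in\alpha),\qquad H_n\ge c\,(-\Delta)\quad(2\le n\le5).
\end{equation}
The first bound is Sobolev's inequality, and it implies the second when $\beta<1$. When $\beta=1$, the case $n=5$ is \eqref{H} after scaling. Smaller $n$ follow by placing the extra particles in widely spread, distant states.

In particular $-2\Delta+V$ is coercive on $\dot H^1(\rr^3)$. Hence $(-2\Delta+V)w=V$ has a unique solution, which is real and even, and $w=(8\pi|x|)^{-1}*(Vf)$. Write $w=\tilde w(N^\beta\cdot)$, so that
\[
\tilde w=N^{\beta-1}(8\pi|x|)^{-1}*\big(v(1-\tilde w)\big).
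\]
For $\beta=1$, $\tilde w$ is a fixed smooth function. For $\beta<1$, a Neumann series gives $\nm{\tilde w}_{L^\infty}\lesssim N^{\beta-1}$. In both cases the equation shows that $v(1-\tilde w)$ is bounded in $C^1$, and therefore
\begin{equation}\label{w}
|f|\lesssim1,\qquad\nm U_{L^1}\lesssim1,\qquad N|\nabla^jw(x)|\lesssim(|x|+N^{-1})^{-1-j}\quad(j\le2).
\end{equation}
Moreover $|\int U-g|\lesssim N^{\beta-1}$ when $\beta<1$.

\subsection{Uniform Bounds and Decay}

Put $\mu(t)=\nm{\phi(t)}_{W^{4,\infty}}$.

\begin{prop}\label{prop-phi}
The solution of \eqref{hartree} exists on $I$ and satisfies
\[
\nm\phi_{H^6}+\nm{\dot\phi}_{H^2}+\mu\lesssim1,\qquad\nm{\dot\phi}_{W^{2,\infty}}\lesssim\mu,\qquad\int_I\mu\lesssim1,\qquad\nm{\phi-\varphi}_{H^1}\lesssim\varepsilon_N.
\]
\end{prop}

\begin{proof}
Suppose first that $\int_J\nm\phi_{L^\infty}^2\lesssim1$ on $J=[0,t_1]$. The $H^6$ norm of the nonlinearity is $\lesssim\nm\phi_{L^\infty}^2\nm\phi_{H^6}$, so Gr\"onwall's inequality bounds $\nm\phi_{H^6}$, and hence $\mu$. The $W^{4,1}$ norm of the nonlinearity is then $\lesssim\mu$. In the spirit of \cite{LS}, we use both bounds in Duhamel's formula:
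\[
\mu(t)\lesssim\jb t^{-3/2}+\int_0^t\min\big\{|t-\tau|^{-3/2}\mu(\tau),\ \nm{\phi(\tau)}_{L^\infty}^2\big\}\,d\tau.
\]
Integration in $t$ gives
\[
\int_J\mu\lesssim1+\int_J\mu^{2/3}\nm\phi_{L^\infty}^{2/3}\lesssim1+\Big(\int_J\mu\Big)^{2/3}.
\]
Thus $\int_J\mu\lesssim1$. The bounds on $\dot\phi$ follow from the equation. This argument only uses that $U$ is a measure of bounded mass. By \eqref{S} it applies to $\varphi$, so $\mu_0=\nm\varphi_{W^{4,\infty}}$ is bounded and integrable on $I$.

Now let $d=\phi-\varphi$. Since $U$ is even, Taylor's formula gives $\nm{U*|\varphi|^2-g|\varphi|^2}_{W^{1,\infty}}\lesssim\varepsilon_N\mu_0^2$. Hence
\[
\nm{(i\partial_t+\Delta)d}_{H^1}\lesssim(\mu_0^2+\nm d_{L^\infty}^2)\nm d_{H^1}+\varepsilon_N\mu_0^2.
\]
As long as $\int_0^t\nm d_{L^\infty}^2\le1$, Gr\"onwall's inequality gives $\nm d_{H^1}\lesssim\varepsilon_N$. The endpoint Strichartz estimate $\nm{e^{it\Delta}u}_{L^2_tL^6_x}\lesssim\nm u$ of \cite{KT} and the embedding $W^{1,6}\subset L^\infty$ then give $\int_0^t\nm d_{L^\infty}^2\lesssim\varepsilon_N^2$. By continuity this holds on all of $I$ for large $N$, and the first part of the proof applies.
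\end{proof}

\section{Estimates for the Pair Excitations}

For a function $K(x_1,\dots,x_n)$ let $D=\nabla_1+\dots+\nabla_n$. As in \cite{Chong}, this derivative is useful because it commutes with the interaction. Let $\nm K_{p,2}$ be the norm of $L^p_{x_1}L^2_{x_2,\dots,x_n}$, and set
\begin{gather*}
\nm K_D=\sum_{j\le2}\nm{D^jK},\qquad\pv K=\nm{|NV_{12}|^{1/2}K},\\
\nm K_*=\inf_{K=K'+K''}\big(\nm{K'}+\nm{K''}_{\infty,2}\big).
\end{gather*}
We use the coordinates $r=x_1-x_2$ and $X=\frac12(x_1+x_2)$, and write $K(r)$ for the function of $(X,x_3,\dots,x_n)$ obtained by fixing $r$. Then
\begin{equation}\label{sobolev}
\pv K\lesssim\sup_r\nm{K(r)},\qquad\nm K_{\infty,2}\lesssim\nm K_D,\qquad\nm K_{4,2}\lesssim\nm K+\nm{DK}.
\end{equation}
The last two bounds are Sobolev's inequality for the $L^2$-valued map $x\mapsto K(x,x+\cdot,\dots,x+\cdot)$. For kernels $K(x,y)$ and $\sigma\in\{0,\frac12\}$ we also put
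\begin{gather*}
\nm K_{*,\sigma}=\nm{\jb{\nabla_y}^{-\sigma}K}_*,\qquad M_0=N^{1/2},\qquad M_{1/2}=L,\\
\nm K_Z=\int_\rr\nm{e^{it\Delta}K}_{\infty,2}\,dt,\qquad\nm K_Y=\int_\rr\pv{e^{it\Delta}K}\,dt.
\end{gather*}
The idea of obtaining uniformity in time from dispersion of the pair kernel is that of \cite{NRS}.

This section proves two propositions. The first concerns the effective equation. The second concerns a corrected kernel that sees the true two-body Hamiltonian.

\begin{prop}\label{prop-kappa}
Equation \eqref{riccati} has a unique solution $\kappa\in C(I;H^2)\cap C^1(I;L^2)$. It is symmetric and satisfies $\nm\kappa_\op\le1-c$, $\nm\kappa_Z\lesssim1$, and
\begin{equation}\label{pair-bounds}
\nm\kappa_D\lesssim1,\qquad\nm\kappa_{H^{1/2}}\lesssim L,\qquad\int_I\nm\kappa_*\lesssim1,\qquad\int_I\nm{\dot\kappa}_{*,\sigma}\lesssim M_\sigma.
\end{equation}
\end{prop}

Suppose that $v$ is supported in $B(0,R_0)$, and fix a radial $\chi\in C_c^\infty$ equal to $1$ on $B(0,2R_0)$. As in \cite{BdOS}, the short-scale correlations are described by
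\[
\zeta(x,y)=\omega(x-y)\phi(x)\phi(y),\qquad\omega=N\chi w.
\]
Defining $b=-\Delta\zeta-m$, we have
\begin{equation}\label{zeta-id}
-\Delta\zeta=m+b,\qquad NV\phi\otimes\phi=m+V\zeta.
\end{equation}

\begin{prop}\label{prop-s2}
Let $s_2\in C(I;H^2)\cap C^1(I;L^2)$ solve the linear problem
\begin{equation}\label{s2}
i\partial_ts_2=H_2s_2+NV\phi\otimes\phi+P(\kappa),\qquad s_2(0)=\kappa_0.
\end{equation}
Then \eqref{pair-bounds} holds with $s_2$ in place of $\kappa$, and
\begin{equation}\label{s2-close}
\nm{s_2-\kappa}\lesssim N^{-1/2}L,\qquad\int_I\pv{s_2+\zeta}^2\lesssim L^2.
\end{equation}
\end{prop}

\subsection{Linear Estimates}

In the next lemma, (a) is Kato smoothing \cite{Kato}, (b) is the collapsing estimate used in \cite{GM2,Chong}, and the mixed dispersive bound behind (c) goes back to \cite{IO}.

\begin{lemma}\label{linear}
Let $k(t)=\nm{|V|^{1/2}e^{-itH_2}|V|^{1/2}}_\op$. For kernels on $\rr^6$ the following hold.
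\begin{enumerate}
\item[(a)] $\int_\rr k\lesssim1$, $\ \nm{NVK}_Y\lesssim N\pv K$, and
\[
\int_\rr\pv{e^{it\Delta}K}^2dt\lesssim N\nm K^2,\qquad\Big\Vert\int_0^te^{i\tau H_2}VK(\tau)\,d\tau\Big\Vert^2\lesssim N^{-1}\int_0^t\pv{K(\tau)}^2d\tau.
\]
\item[(b)] $\int_\rr\pv{e^{it\Delta}K}^2dt\lesssim\nm K_{H^{1/2}}^2$.
\item[(c)] $\nm K_Z\lesssim\nm K_D+\nm K_{1,2}$ and $\nm K_Y\lesssim N^{1/2}\nm K+\nm K_{1,2}$. The term $\nm K_{1,2}$ may be omitted if $K$ is supported in $|r|\lesssim1$.
\item[(d)] $\nm{KB}_Z\le\nm K_Z\nm B_\op$ and $\nm{KB}_Y\lesssim\nm K_Z\nm B$.
\item[(e)] $\int_\rr\nm{e^{it\Delta}(NVK)}_{*,\sigma}\,dt\lesssim M_\sigma\pv K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $k_0$ be the analogue of $k$ for the free evolution. The center of mass separates, and dispersion in $r$ gives $k_0(t)\lesssim\min\{N^{3\beta-1},N^{-1}|t|^{-3/2}\}$. Thus $\int k_0\lesssim N^{\beta-1}$. The function $k$ is even, and $k(t)\le k_0(t)+\int_0^tk_0(t-\tau)k(\tau)\,d\tau$ for $t\ge0$. This proves $\int k\lesssim1$ when $\beta<1$.

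When $\beta=1$, $\int k$ is independent of $N$ by scaling. We use the theorem of Goldberg and Schlag \cite{GS}: if $H$ is a Schr\"odinger operator on $\rr^3$ with potential $O(\jb x^{-3-\varepsilon})$, and zero is neither an eigenvalue nor a resonance, then $\nm{e^{-itH}P_{\rm ac}}_{L^1\to L^\infty}\lesssim|t|^{-3/2}$. For $H=-\Delta+\frac12v$, a zero-energy eigenfunction or resonance would belong to $\dot H^1$, which \eqref{coercive} excludes. Also $P_{\rm ac}=1$, since $H\ge0$ and $v\in C_c^\infty$. So $k\lesssim\jb t^{-3/2}$ for $N=1$.

The bound on $\nm{NVK}_Y$ follows from $\int k_0\lesssim1$. The other two follow from $\int(k_0+k)\lesssim1$ by the $TT^*$ argument and Young's inequality.

(b) Take the Fourier transform in $r$, use polar coordinates, and apply Plancherel's theorem in $t$. This gives $\sup_r\int\nm{(e^{it\Delta}K)(r)}^2dt\lesssim\nm{|\nabla_r|^{1/2}K}^2$.

(c) For $|t|\le1$ use \eqref{sobolev} and (a), respectively. For $|t|>1$, the explicit kernel of $e^{it\Delta_x}$ gives
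\begin{equation}\label{disp}
\nm{e^{it\Delta}K}_{\infty,2}\lesssim|t|^{-3/2}\nm K_{L^2_yL^1_x}\le|t|^{-3/2}\nm K_{1,2}.
\end{equation}
It also gives $|e^{it\Delta}K(x,y)|\lesssim|t|^{-3/2}\int|e^{it\Delta_y}K(x',y)|\,dx'$. The right side depends only on $y$, so $\pv{e^{it\Delta}K}\lesssim|t|^{-3/2}\nm K_{1,2}$. If $K$ is supported in $|r|\lesssim1$, then $\nm K_{L^2_yL^1_x}+\nm K_{L^1_rL^2_X}\lesssim\nm K$, and we use \eqref{disp} and dispersion in $r$.

(d) We have $e^{it\Delta}(KB)=(e^{it\Delta_x}K)(e^{it\Delta_y}B)$. It remains to note that $\nm{KB}_{\infty,2}\le\nm K_{\infty,2}\nm B_\op$ and $|(KB)(x,y)|\le\nm K_{\infty,2}\nm{B(\cdot,y)}$.

(e) Let $\pv K=1$ and $K'=NVK$. Then $\nm{K'}\lesssim N^{3/2}$, and Cauchy--Schwarz bounds $K'$ in $L^2_yL^1_x$ and in $L^2_xL^1_y$. By \eqref{disp} the integrand is $\lesssim\min\{N^{3/2},|t|^{-3/2}\}$, which settles $\sigma=0$.

For $\sigma=\frac12$ and $|t|\le1$, split the frequencies in $y$ at $\Lambda=|t|^{-1}$. The low frequencies of $\jb{\nabla_y}^{-1/2}e^{it\Delta}K'$ have $L^2$ norm $\lesssim\Lambda\nm{K'}_{L^2_xL^1_y}$. The high frequencies have $L^\infty_xL^2_y$ norm $\lesssim\Lambda^{-1/2}|t|^{-3/2}$. So the integrand is $\lesssim\min\{N^{3/2},|t|^{-1},|t|^{-3/2}\}$, whose integral is $\lesssim L$.
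\end{proof}

\begin{lemma}\label{zeta}
Each $K\in\{\zeta,\dot\zeta,b\}$ satisfies
\[
\nm K_D+\nm K_Z\lesssim\mu,\qquad\nm K_{H^{1/2}}\lesssim L\mu,\qquad\nm K_Y\lesssim N^{1/2}\mu,\qquad\pv K\lesssim N\mu.
\]
\end{lemma}

\begin{proof}
We have $-2\Delta\omega=U+\omega_1$, where $\omega_1$ has fixed compact support and is bounded in $C^1$. Hence
\[
b=\big(\omega_1-2\nabla\omega\cdot(\nabla_x-\nabla_y)-\omega\Delta\big)(\phi\otimes\phi).
\]
The function $(\nabla_x-\nabla_y)(\phi\otimes\phi)$ vanishes at $r=0$, which gains a factor $|r|$. With $\ell=|r|+N^{-1}$, \eqref{w} and Proposition \ref{prop-phi} give in all three cases
\[
\sum_{j\le2}\nm{D^jK(r)}\lesssim\mu\ell^{-1},\qquad\nm{\nabla_rK(r)}\lesssim\mu\ell^{-2},
\]
and $K$ is supported in $|r|\lesssim1$. This bounds $\nm K_D$ and $\pv K$, and Lemma \ref{linear}(c) bounds the $Z$ and $Y$ norms. Finally, split $K$ smoothly into $O(L)$ pieces on which $\ell\sim2^{-j}$. Each has $L^2$ norm $\lesssim2^{-j/2}\mu$ and $H^1$ norm $\lesssim2^{j/2}\mu$, hence $H^{1/2}$ norm $\lesssim\mu$.
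\end{proof}

Let $B$ be one of $h,m,\dot h,\dot m$ or their complex conjugates. It is an integral against $U(z)\,dz$ of translations followed by multiplications. The multipliers have norms $\lesssim1$ in $L^1$, $\lesssim\mu$ in $L^2$, and $\lesssim\mu^2$ in $W^{2,\infty}$. On kernels, $D$ is the derivation $[\nabla,\cdot]$. Therefore
\begin{equation}\label{coeff}
\sum_{j\le2}\nm{D^jB}_\op\lesssim\mu^2,\qquad\nm{BK}\lesssim\mu\nm K_*,\qquad\nm{BK}_{1,2}\lesssim\min\{\mu\nm K,\nm K_*\}.
\end{equation}

\subsection{Proof of Proposition \ref{prop-kappa}}

For fixed $N$, the map $(t,\kappa)\mapsto m+P(\kappa)$ is $C^1$ on $I\times L^2$. Standard semigroup theory gives a unique local solution with the stated regularity, which is symmetric and continues while $\nm\kappa$ stays bounded. Write $P=P(\kappa)$ and $A=h+\kappa\bar m$. Let $u(t,\tau)$ be the propagator of $-\Delta+A(t)$ on $L^2(\rr^3)$.

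\emph{Step 1: Bounds at fixed time.} By \eqref{riccati}, the operator $\Xi=1-\kappa\bar\kappa$ solves $i\dot\Xi=(-\Delta+A)\Xi-\Xi(-\Delta+A)^*$. Thus $\Xi(t)=u(t,0)\Xi(0)u(t,0)^*\ge0$. It follows that $\nm\kappa_\op\le1$ and $\nm A_\op\lesssim\mu^2$. So $u$ and $u^{-1}$ are uniformly bounded, and $\Xi(t)\ge c>0$.

By \eqref{zeta-id}, the kernel $q=\kappa+\zeta$ solves
\begin{equation}\label{q}
(i\partial_t+\Delta)q=\mathcal J:=P+i\dot\zeta-b.
\end{equation}
Successively for $j=0,1,2$, \eqref{coeff} gives $\nm{D^jP}\lesssim\mu^2(1+\nm{D^j\kappa})$. Lemma \ref{zeta} and Gr\"onwall's inequality give $\nm\kappa_D\lesssim1$. In particular $\kappa$ exists on $I$.

Now $\nm{[\nabla,A]}_\op\lesssim\mu^2$. Hence $A$ and $h$ have norm $\lesssim\mu^2$ on $H^s$ for $|s|\le1$, and $u$ is uniformly bounded on these spaces. Since $P=h\kappa+\kappa A^T$, we get $\nm P_{H^{1/2}}\lesssim\mu^2\nm\kappa_{H^{1/2}}$. Another application of Gr\"onwall's inequality yields
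\begin{equation}\label{J}
\nm\kappa_{H^{1/2}}\lesssim L,\qquad\nm{\mathcal J}_D\lesssim\mu,\qquad\nm{\mathcal J}_{H^{1/2}}\lesssim L\mu.
\end{equation}

\emph{Step 2: Dispersion of $\kappa$.} A solution of $(i\partial_t+\Delta)K=KA^T+\mathcal S$ is given by
\begin{equation}\label{duhamel}
K(t)=\big(e^{it\Delta_x}K(0)\big)u(t,0)^T-i\int_0^t\big(e^{i(t-\tau)\Delta_x}\mathcal S(\tau)\big)u(t,\tau)^T\,d\tau.
\end{equation}
The factors $u^T$ act only on $y$, so they are bounded for $\nm\cdot_{\infty,2}$, $\nm\cdot_Z$ and $\nm\cdot_{*,\sigma}$. For $K=q$ the source is $\mathcal S=h\kappa-\zeta A^T+i\dot\zeta-b$. Lemma \ref{linear}(c),(d), Lemma \ref{zeta} and \eqref{coeff} give $\nm{\mathcal S}_Z\lesssim\mu$ and $\nm{q(0)}_Z\lesssim1$. We conclude that
\[
\sup_I\nm\kappa_Z+\int_I\nm\kappa_{\infty,2}\lesssim1,\qquad\nm P_Z\lesssim\mu.
\]

\emph{Step 3: Dispersion of $\dot\kappa$.} Formula \eqref{duhamel} holds for $K=\dot\kappa$ with
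\[
i\dot\kappa(0)=m(0)-\Delta\kappa_0+P(0),\qquad\mathcal S=\dot m+P'+h\dot\kappa+\kappa(\bar m\dot\kappa),
\]
where $P'=\dot h\kappa+\kappa(\dot h^T+\dot{\bar m}\kappa)$. As in Step 2, $\nm{P'}_Z\lesssim\mu$. Both $m$ and $\dot m$ have the form $NVK$ with $\pv K\lesssim\mu$, so Lemma \ref{linear}(e) applies to them. For the last two terms of $\mathcal S$ we use \eqref{disp} and \eqref{coeff}. Thus $y=\nm{\dot\kappa}_{*,\sigma}$ satisfies
\[
y(t)\le y_0(t)+C\int_0^t\vartheta(t,\tau)y(\tau)\,d\tau,\qquad\int_Iy_0\lesssim M_\sigma,
\]
with
\[
\vartheta(t,\tau)=\min\{\mu(\tau),|t-\tau|^{-3/2}\}+\mu(\tau)\nm{e^{i(t-\tau)\Delta}\kappa(\tau)}_{\infty,2}.
\]
First, $\vartheta\lesssim\mu(\tau)$ by \eqref{sobolev}, so Gr\"onwall's inequality gives $\int_I\mu y\lesssim\int_I\mu y_0\lesssim M_\sigma$. Second, $\int\vartheta(t,\tau)\,dt\lesssim\mu(\tau)^{1/3}$. On compact intervals $[0,t_1]\subset I$ we therefore have
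\[
\int y\le\int y_0+C\int\mu^{1/3}y\le\int y_0+\frac12\int y+C'\int\mu y.
\]
This proves the last bound in \eqref{pair-bounds}.\qed

\subsection{Proof of Proposition \ref{prop-s2}}

We first show that
\begin{equation}\label{traces}
\int_I\pv q^2\lesssim L^2,\qquad\int_I\pv q\lesssim N^{1/2},\qquad\pv{q(0)}+\int_I\pv{\dot q}\lesssim N.
\end{equation}
The first bound follows from \eqref{q}, \eqref{J} and Lemma \ref{linear}(b). For the others, note that the $Y$ norm is invariant under transposition. Up to transposition, the terms of $P$ and $\dot P$ are
\[
h\kappa,\quad\dot h\kappa,\quad h\dot\kappa,\qquad\kappa(\bar m\kappa),\quad\kappa(\dot{\bar m}\kappa),\quad\kappa(\bar m\dot\kappa).
\]
Apply Lemma \ref{linear}(c) to the first three and (d) to the last three. By \eqref{coeff},
\[
\nm P_Y\lesssim N^{1/2}\mu,\qquad\nm{\dot P}_Y\lesssim N^{1/2}(\mu+\nm{\dot\kappa}_*).
\]
Also $\nm m_Y+\nm{\dot m}_Y\lesssim N\mu$ by (a). Duhamel's formula for the free evolution now gives
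\[
\int_I\pv q\le\nm{q(0)}_Y+\int_I\nm{\mathcal J}_Y\lesssim N^{1/2},\qquad
\int_I\pv{\dot\kappa}\le\nm{\dot\kappa(0)}_Y+\int_I\nm{\dot m+\dot P}_Y\lesssim N.
\]
Together with Lemma \ref{zeta}, this proves \eqref{traces}.

Put $\rho=s_2+\zeta$ and $\eta=s_2-\kappa=\rho-q$. Then $\eta(0)=0$, and \eqref{zeta-id} gives
\begin{equation}\label{three}
(i\partial_t-H_2)\rho=\mathcal J,\qquad(i\partial_t-H_2)\eta=Vq,\qquad(i\partial_t+\Delta)\eta=V\rho.
\end{equation}
The group $e^{-itH_2}$ commutes with $D$. By \eqref{coercive} it is uniformly bounded on $H^1$, hence on $H^{1/2}$. So the first equation and \eqref{J} give $\nm{s_2}_D\lesssim1$ and $\nm{s_2}_{H^{1/2}}\lesssim L$.

The second equation, Lemma \ref{linear}(a) and \eqref{traces} give $\nm\eta\lesssim N^{-1/2}L$. Since $i\dot\eta(0)=Vq(0)$, the same equation also gives
\[
\pv\eta\le k*\pv q,\qquad\pv{\dot\eta}\le k\,\pv{q(0)}+k*\pv{\dot q},
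\]
with convolution in time. Hence \eqref{traces} holds for $\rho$ too, and \eqref{s2-close} follows.

Finally, apply Lemma \ref{linear}(e) to the third equation and to its time derivative:
\[
\int_I\nm\eta_*\lesssim\frac{M_0}N\int_I\pv\rho\lesssim1,\qquad
\int_I\nm{\dot\eta}_{*,\sigma}\lesssim\frac{M_\sigma}N\Big(\pv{\rho(0)}+\int_I\pv{\dot\rho}\Big)\lesssim M_\sigma.
\]
Adding the bounds for $\kappa$ completes the proof.\qed

\section{Estimates for the Higher Excitations}

Let $G(x_1,\dots,x_n)$ be symmetric in $(x_1,x_2)$ and in $(x_3,\dots,x_n)$. For a pair $\alpha$, let $G^\alpha$ be $G$ with the variables of $\alpha$ in the first two slots. For $3\le n\le5$ define the symmetric function
\[
\Gamma G=-(H_n+1)^{-1}\sum_\alpha V_\alpha G^\alpha.
\]
Set $s_1=\Phi=\sqrt N\phi$ and take $s_2$ from \eqref{s2}. Define recursively
\begin{gather}
G_n=\sum_{J\sqcup J'=\{3,\dots,n\}}s_{|J|+1}(x_1,x_J)\,s_{|J'|+1}(x_2,x_{J'})\qquad(n\ge2),\label{Gn}\\
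s_n=\Gamma G_n\quad(n=3,4,5),\qquad s_n=0\quad(n\ge6),\qquad T_n=s_n+G_n.\notag
\end{gather}
Thus $T_n=0$ for $n>10$, and
\begin{equation}\label{sn}
-\Delta s_n+\sum_\alpha V_\alpha T_n^\alpha=-s_n\qquad(n=3,4,5).
\end{equation}

\begin{prop}\label{prop-sn}
Let $\nu_n=N^{1-n/2}$. For $n=3,4,5$ we have $s_n\in C(I;H^2)\cap C^1(I;L^2)$ and
\begin{gather}
\nm{s_n}_D+\int_I\nm{s_n}\lesssim\nu_n,\qquad\nm{\Delta s_n}\lesssim N,\qquad\int_I\nm{\dot s_n}\lesssim N^{-1/2}L,\label{sn-size}\\
\pv{T_n-f(x_1-x_2)G_n}\lesssim N^{1/2}\nu_nL.\label{factor}
\end{gather}
For all $n\ge3$, if $K$ is $s_n$ or a summand of $G_n$, then
\begin{equation}\label{Tn}
\pv K+\int_I\pv K\lesssim N\nu_n.
\end{equation}
\end{prop}

Estimate \eqref{factor} says that a colliding pair acquires the factor $f$ even in the presence of other excited particles. This is how $U$ replaces $NV$ in every term of \eqref{system}.

For the proof we need two lemmas. Write
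\[
R=(1-\Delta)^{-1}=\tfrac12(\lambda^2-\Delta_r)^{-1},\qquad\lambda^2=\tfrac12\Big(1-\tfrac12\Delta_X-\sum_{j\ge3}\Delta_j\Big).
\]
In the variable $r$, $R$ has the operator-valued kernel $e^{-\lambda|r-r'|}/(8\pi|r-r'|)$. Put
\[
\Theta(G)=\sup_r\nm{\lambda^{1/2}G(r)}+\sup_{r\ne r'}\frac{\nm{G(r)-G(r')}}{|r-r'|^{1/2}}.
\]

\begin{lemma}\label{product}
Let $G=A(x_1,x_J)B(x_2,x_{J'})$ be a pointwise product. Then
\begin{gather*}
\pv G\lesssim\min\{\nm A_*\nm B_D,\ \nm A_D\nm B_*\},\qquad\sum_{j\le2}\pv{D^jG}\lesssim\nm A_D\nm B_D,\\
\Theta(G)\lesssim\nm A_D\nm B_D+\nm A_{H^{1/2}}\nm B_D+\nm A_D\nm B_{H^{1/2}}.
\end{gather*}
\end{lemma}

\begin{proof}
Fix $r$. H\"older's inequality in $X$, the Leibniz rule and \eqref{sobolev} bound $\nm{G(r)}$ and $\nm{D^jG(r)}$ as claimed. Since $D=\nabla_X+\sum_{j\ge3}\nabla_j$, we have $\lambda\lesssim1+|D|+\sum_{j\ge3}|\nabla_j|$. Each $|\nabla_j|^{1/2}$ with $j\ge3$ acts on one factor only, and we put the other factor in $L^\infty L^2$. For the difference quotient we argue in the same way, using $\nm{A(\cdot+z,\cdot)-A}\lesssim|z|^{1/2}\nm A_{H^{1/2}}$.
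\end{proof}

\begin{lemma}\label{resolvent}
Let $3\le n\le5$ and $s=\Gamma G$.
\begin{enumerate}
\item[(a)] $\pv s+N\nm s+NL^{-1}\nm s_{H^{1/2}}+N^{-1/2}\nm{\Delta s}\lesssim\pv G$.
\item[(b)] If $n=3$, then $\nm s\lesssim N^{-1}\pv{\jb{\nabla_3}^{-1/2}G}+N^{-3/2}\pv G$.
\item[(c)] $\pv{s+w(x_1-x_2)G}\lesssim N^{-1/2}\Theta(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a fixed value of $\lambda$, the Hilbert--Schmidt norm of $(\lambda^2-\Delta_r)^{-1}|V|^{1/2}$ is $C\lambda^{-1/2}\nm V_{L^1}^{1/2}$. This gives the first of the bounds
\begin{equation}\label{R1}
\nm{\lambda^{1/2}R|V_{12}|^{1/2}}_\op\lesssim N^{-1/2},\qquad\nm{\jb\nabla^{1/2}R|V_{12}|^{1/2}}_\op\lesssim N^{-1/2}L.
\end{equation}
For the second it suffices to estimate $\jb{\nabla_r}^{-3/2}|V|^{1/2}$. Frequencies below $N$ contribute $N^{-1/2}L^{1/2}$ in Hilbert--Schmidt norm. Higher frequencies contribute $N^{-3/2}\nm V_{L^\infty}^{1/2}\lesssim N^{-1/2}$ in operator norm.

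For $j\ge3$, the operator $\jb{\nabla_j}\lesssim\lambda$ commutes with $R$ and $V_{12}$. So \eqref{coercive} and \eqref{R1} give
\begin{equation}\label{R2}
\nm{|V_\alpha|^{1/2}R|V_{12}|^{1/2}\jb{\nabla_j}^{-1/2}}_\op\lesssim N^{-1/2}\qquad(j\in\alpha,\ j\ge3).
\end{equation}

(a) By \eqref{coercive}, $|V_\alpha|^{1/2}(H_n+1)^{-1/2}$ is uniformly bounded, so $\pv s\lesssim\pv G$. With $T=s+G$ we have the Faddeev decomposition
\begin{equation}\label{faddeev}
s=-\sum_\alpha RV_\alpha T^\alpha.
\end{equation}
The remaining bounds follow from \eqref{R1} and $\nm{V_{12}T}\lesssim N^{1/2}\pv T$.

(b) By \eqref{faddeev} and \eqref{R1}, $\nm s\lesssim N^{-1}\pv{\jb{\nabla_3}^{-1/2}T}$. Put $s'=-R(V_{13}T^{13}+V_{23}T^{23})$. Then $(1+RV_{12})T=G+s'$, that is,
\[
T=\big(1-(1-\Delta+V_{12})^{-1}V_{12}\big)(G+s').
\]
The operator on the right commutes with $\nabla_3$ and is bounded for $\pv\cdot$ by \eqref{coercive}. The adjoint of \eqref{R2} gives $\pv{\jb{\nabla_3}^{-1/2}s'}\lesssim N^{-1/2}\pv T\lesssim N^{-1/2}\pv G$, which proves (b).

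(c) Let $\tilde s=-\sum_\alpha RV_\alpha(fG)^\alpha$ and $e=\tilde s+wG$. Then $(H_n+1)(s-\tilde s)=-\sum_\alpha V_\alpha e^\alpha$, so $s+wG=e+\Gamma e$. By (a) it suffices to estimate $\pv e$. After relabeling the variables, \eqref{R2} bounds the terms of $\tilde s$ with $\alpha\ne\{1,2\}$ by $CN^{-1/2}\Theta(G)$. What remains of $e$ is
\[
(wG-RV_{12}fG)(r)=\int\frac{(Vf)(r')}{8\pi|r-r'|}\Big(G(r)-e^{-\lambda|r-r'|}G(r')\Big)dr'.
\]
Since $1-e^{-z}\le z^{1/2}$ for $z\ge0$, its norm is at most
\[
C\Theta(G)\int|V(r')|\,|r-r'|^{-1/2}dr'\lesssim N^{-1+\beta/2}\Theta(G)\le N^{-1/2}\Theta(G),
\]
uniformly in $r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-sn}]
By Propositions \ref{prop-phi} and \ref{prop-s2}, the bounds
\begin{equation}\label{induction}
\nm{s_n}_D\lesssim\nu_n,\quad\nm{s_n}_{H^{1/2}}\lesssim\nu_nL,\quad\int_I\nm{s_n}_*\lesssim\nu_n,\quad\int_I\nm{\dot s_n}_*\lesssim N^{1/2}\nu_n
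\end{equation}
hold for $n=1,2$. Assume them for all indices below $n$. Since $\nu_j\nu_{n-j}=N\nu_n$, Lemma \ref{product} shows that each summand $K$ of $G_n$ satisfies
\[
\sum_{j\le2}\pv{D^jK}+\int_I\pv K+N^{-1/2}\int_I\pv{\dot K}+L^{-1}\Theta(K)\lesssim N\nu_n.
\]
The map $\Gamma$ commutes with $D$ and $\partial_t$. So Lemma \ref{resolvent}(a) gives the regularity of $s_n$ and \eqref{induction} at level $n$, even with $\nm\cdot$ in place of $\nm\cdot_*$. It also gives \eqref{Tn} and $\nm{\Delta s_n}\lesssim N$. As $T_n-fG_n=s_n+wG_n$, part (c) gives \eqref{factor}.

For $n=4,5$ the bound on $\dot s_n$ in \eqref{sn-size} follows from $N^{1/2}\nu_n\le N^{-1/2}$. For $n=3$ we have $G_3=\Phi(x_1)s_2(x_2,x_3)+\Phi(x_2)s_2(x_1,x_3)$, and Lemma \ref{product} gives
\[
\pv{\jb{\nabla_3}^{-\sigma}\dot G_3}\lesssim N^{1/2}(\mu+\nm{\dot s_2}_{*,\sigma}).
\]
By Lemma \ref{resolvent}(b), $\int_I\nm{\dot s_3}\lesssim N^{-1/2}M_{1/2}+N^{-1}M_0\lesssim N^{-1/2}L$.
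\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{The Equation in Fock Space}

Let $F=i\dot\Phi+\Delta\Phi=(U*|\phi|^2)\Phi$, and let $\mathcal K$ be the second quantization of $-\Delta$. The Weyl relations give
\begin{equation}\label{conj}
(\mathcal H-i\partial_t)W(\Phi)\xi=W(\Phi)\big(\mathcal L+c_N(t)-i\partial_t\big)\xi,
\end{equation}
where $c_N(t)$ is real and
\[
\mathcal L=\mathcal K-a^*(F)-a(F)+\frac12\int V(x-y)(a_x^*+\bar\Phi(x))(a_y^*+\bar\Phi(y))(a_x+\Phi(x))(a_y+\Phi(y)).
\]
Our approximate solution is
\[
\xi=E(Q)\Omega_{s_2},\qquad Q=[s_3]+[s_4]+[s_5],\qquad E(z)=\sum_{j=0}^4\frac{z^j}{j!}.
\]
By \eqref{s2-close}, $\nm{s_2}_\op\le1-c/2$, so \eqref{gauss} applies to $s_2$. Since $s_1,\dots,s_5\in C(I;H^2)\cap C^1(I;L^2)$, the vector $W(\Phi)\xi$ is $C^1$ in time and lies in the domains of $\mathcal K$ and $\cN^2$, hence of $\mathcal H$. The vacuum component of $\xi$ is $1$, so $\nm\xi\ge1$.

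Define the contractions
\begin{gather*}
C_0s=\int\bar F(x)s(x,\cdot)\,dx,\qquad(C_1T)(x,\cdot)=\int V(x-y)\bar\Phi(y)T(x,y,\cdot)\,dy,\\
C_2T=\frac12\int V(x-y)\bar\Phi(x)\bar\Phi(y)T(x,y,\cdot)\,dx\,dy.
\end{gather*}
By Cauchy--Schwarz,
\begin{equation}\label{contr}
\begin{aligned}
\nm{C_0s}&\lesssim N^{1/2}\mu\nm s,&\qquad\nm{C_1T}&\lesssim N^{-1/2}\mu\pv T,\\
\nm{C_2T}&\lesssim\mu\pv T,&\nm{V_{12}T}&\lesssim N^{1/2}\pv T.
\end{aligned}
\end{equation}
Let $\Sym$ denote the average over permutations. Set $r_0=C_2T_2\in\mathbb C$ and
\begin{align*}
r_1&=-F+C_1T_2+C_2T_3-C_0s_2,\\
r_n&=(-i\partial_t-\Delta)s_n+\sum_\alpha V_\alpha T_n^\alpha+n\Sym C_1T_{n+1}+C_2T_{n+2}-C_0s_{n+1}\qquad(2\le n\le10).
\end{align*}
Expanding the $T_n$ by \eqref{Gn}, write $\sum_{n=0}^{10}[r_n]=\mathcal R_0+\mathcal R_1+\mathcal R_2$, where $\mathcal R_j$ collects the terms with exactly $j$ factors from $s_3,s_4,s_5$.

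\begin{lemma}\label{algebra}
We have $(\mathcal L-i\partial_t)\xi=\big(\mathcal R_0E(Q)+\mathcal R_1E'(Q)+\mathcal R_2E''(Q)\big)\Omega_{s_2}$.
\end{lemma}

\begin{proof}
The creation operators commute. On functions of them applied to $\Omega$, the operators $\partial_t$, $\mathcal K$ and $a_x$ act as derivations, which send $[s]$ to $[\dot s]$, $[-\Delta s]$ and $[s(x,\cdot)]$ for symmetric $s$. Thus $\mathcal L-i\partial_t$ is a differential operator of second order. The chain rule gives an identity of the stated form, in which the coefficient of $E^{(j)}(Q)$ is independent of $E$ and homogeneous of degree $j$ in $Q$.

The sum of the three coefficients can therefore be computed with the formal power series $e^S\Omega$, where $S=[s_2]+Q$. Let $S_x$ and $S_{xy}$ be the derivatives of $S$ with respect to the creation operators. By \eqref{Gn},
\begin{align*}
(a_x+\Phi(x))(a_y+\Phi(y))e^S\Omega&=\big(S_{xy}+(S_x+\Phi(x))(S_y+\Phi(y))\big)e^S\Omega\\
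&=\sum_{n\ge2}[T_n(x,y,\cdot)]\,e^S\Omega.
\end{align*}
Multiply by $\frac12V(x-y)(a_x^*+\bar\Phi(x))(a_y^*+\bar\Phi(y))$ and integrate. The parts with two, one and no creation operators turn $T_n$ into $[\sum_\alpha V_\alpha T_n^\alpha]$, $(n-1)[C_1T_n]$ and $[C_2T_n]$, respectively. The remaining terms of $\mathcal L-i\partial_t$ contribute $-[F]+\sum_{n\ge2}\big([(-i\partial_t-\Delta)s_n]-[C_0s_n]\big)$. Collecting equal degrees gives the $r_n$.
\end{proof}

\subsection{Estimates for the Error Terms}

\begin{prop}\label{residual}
We have $\displaystyle\sum_{n=1}^{10}\int_I\nm{r_n}\lesssim N^{-1/2}L$.
\end{prop}

\begin{proof}
\emph{The case $n\ge3$.} By \eqref{contr} and Proposition \ref{prop-sn}, the three contractions in $r_n$ have norm $\lesssim\mu\nu_n\le\mu N^{-1/2}$. For $n\le5$, the other terms add up to $-i\dot s_n-s_n$ by \eqref{sn}, and \eqref{sn-size} applies. For $n\ge6$ they equal $\sum_\alpha V_\alpha G_n^\alpha$. By \eqref{Tn}, the norm of this sum has time integral $\lesssim N^{3/2}\nu_n\le N^{-1/2}$.

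\emph{The case $n=2$.} From $U=NVf$ and \eqref{Gn} we obtain the exact identities
\begin{equation}\label{exact}
\begin{aligned}
C_1(fG_2)&=F,&\qquad C_2(fG_3)&=C_0s_2,\\
C_1(fG_3)&=hs_2,&C_2(fG_4)&=C_0s_3+s_2\bar ms_2.
\end{aligned}
\end{equation}
Equation \eqref{s2} reads $(-i\partial_t-\Delta)s_2+VT_2=-P(\kappa)$. Hence
\[
r_2=P(s_2)-P(\kappa)+2\Sym C_1(T_3-fG_3)+C_2(T_4-fG_4).
\]
By \eqref{coeff}, \eqref{s2-close}, \eqref{factor} and \eqref{contr}, $\nm{r_2}\lesssim\mu N^{-1/2}L$.

\emph{The case $n=1$.} On the support of $V$ we have $T_2=fG_2+s_2+\zeta$. So \eqref{exact} gives
\[
r_1=C_1(s_2+\zeta)+C_2(s_3+wG_3).
\]
By \eqref{s2-close} and Cauchy--Schwarz in time, the first term contributes $\lesssim N^{-1/2}L$.

For the second term \eqref{factor} is too weak, and we test the equation for $s_3$ against $\zeta$ instead. Write $(K,s)=\int\overline{K(x_1,x_2)}\,s(x_1,x_2,x_3)\,dx_1dx_2$, a function of $x_3$. By \eqref{zeta-id} and \eqref{sn},
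\begin{align*}
2C_2(s_3+wG_3)&=(m,s_3)+(\zeta,V_{12}T_3)\\
&=\big(\zeta,-(\Delta_1+\Delta_2)s_3+V_{12}T_3\big)-(b,s_3)\\
&=\Delta_3(\zeta,s_3)-(\zeta+b,s_3)-\big(\zeta,V_{13}T_3^{13}+V_{23}T_3^{23}\big).
\end{align*}
Integration by parts gives $\nabla_3(K,s)=(DK,s)+(K,Ds)$. So the first two terms on the last line have norm $\lesssim(\nm\zeta_D+\nm b)\nm{s_3}_D\lesssim\mu N^{-1/2}$. For the third, Cauchy--Schwarz in $(x_1,x_2)$ gives
\[
\nm{(\zeta,V_{13}T_3^{13})}\le\nm\zeta_{\infty,2}\nm V_{L^1}^{1/2}\nm{|V_{12}|^{1/2}T_3}\lesssim\mu N^{-1}\pv{T_3}\lesssim\mu N^{-1/2},
\]
and the term with $V_{23}$ is the same. Since $\int_I\mu\lesssim1$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{algebra}, $(\mathcal L-r_0-i\partial_t)\xi=\mathcal E$, where
\[
\mathcal E=\sum_{n=1}^{10}[r_n]\xi-\Big(\mathcal R_1\frac{Q^4}{24}+\mathcal R_2\Big(\frac{Q^3}6+\frac{Q^4}{24}\Big)\Big)\Omega_{s_2}.
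\]
By \eqref{contr} and Proposition \ref{prop-sn}, every kernel in $\mathcal R_1$ and $\mathcal R_2$, other than the $\dot s_n$, has norm $\lesssim N$. The function $\delta=\sum_{n=3}^5\nm{s_n}$ satisfies $\sup_I\delta+\int_I\delta\lesssim N^{-1/2}$. Therefore \eqref{bracket}, \eqref{gauss} and Proposition \ref{residual} give
\begin{equation}\label{E}
\int_I\nm{\mathcal E}\lesssim\sum_{n=1}^{10}\int_I\nm{r_n}+\int_I\Big(N+\sum_{n=3}^5\nm{\dot s_n}\Big)\delta^3\lesssim N^{-1/2}L.
\end{equation}

The number $r_0$ need not be real, but normalization removes its imaginary part. Indeed, since $\mathcal L$ is symmetric,
\[
\frac d{dt}\log\nm\xi=-\operatorname{Im}r_0-\frac{\operatorname{Im}\langle\xi,\mathcal E\rangle}{\nm\xi^2}.
\]
Thus $\hat\xi=\xi/\nm\xi$ satisfies $\nm{(\mathcal L-\operatorname{Re}r_0-i\partial_t)\hat\xi}\le2\nm{\mathcal E}$. Choose
\[
\theta_N(t)=-\int_0^t(c_N+\operatorname{Re}r_0),\qquad\tilde\psi=e^{i\theta_N}W(\Phi)\hat\xi.
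\]
By \eqref{conj}, $\nm{(\mathcal H-i\partial_t)\tilde\psi}\le2\nm{\mathcal E}$. Unitarity of $e^{-it\mathcal H}$ and \eqref{E} give
\[
\nm{\tilde\psi(t)-e^{-it\mathcal H}\tilde\psi(0)}\lesssim N^{-1/2}L\qquad(t\in I).
\]
Finally, \eqref{bracket}, \eqref{gauss} and \eqref{s2-close} give $\nm{\xi-\Omega_\kappa}\lesssim\delta+\nm{s_2-\kappa}\lesssim N^{-1/2}L$. Both vectors have norm at least $1$, so $\nm{\tilde\psi-\psi_{\rm approx}}\lesssim N^{-1/2}L$ on $I$. Using this at times $0$ and $t$ proves the theorem.
\end{proof}

\section{Application: The Focusing NLS and Gross--Pitaevskii Equations}

We pass to the $N$-particle sector by projection, as in \cite{RS}. This costs a factor $N^{1/4}$, which the rate in Theorem \ref{main} can absorb.

\begin{proof}[Proof of Theorem \ref{derivation}]
Take $\kappa_0=0$ and let $\Pi_N$ be the projection onto the $N$th sector. Then $\Psi_N=d_N\Pi_N\psi_{\rm exact}$, where $d_N=(e^{-N}N^N/N!)^{-1/2}\lesssim N^{1/4}$. Theorem \ref{main} gives the $N$-body norm approximation
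\begin{equation}\label{Nnorm}
\sup_{t\in I}\nm{\Psi_N(t)-d_N\Pi_N\psi_{\rm approx}(t)}\lesssim N^{-1/4}L.
\end{equation}

Let $\cN_+$ be the second quantization of $1-|\phi(t)\rangle\langle\phi(t)|$. It commutes with $\Pi_N$ and with $W(\sqrt N\phi(t))$. Hence $\nm{\cN_+^{1/2}\Pi_N\psi_{\rm approx}}\lesssim1$ by \eqref{gauss}. Since $\cN_+\le N$ on the $N$th sector, \eqref{Nnorm} yields
\[
\big(1-\langle\phi,\gamma_N^{(1)}\phi\rangle\big)^{1/2}=N^{-1/2}\nm{\cN_+^{1/2}\Psi_N}\lesssim N^{-1/4}L+N^{-1/2}d_N\lesssim N^{-1/4}L.
\]
The trace norm of $\gamma_N^{(1)}-|\phi\rangle\langle\phi|$ is at most twice the left side. By Proposition \ref{prop-phi}, replacing $\phi$ by $\varphi$ costs $O(\varepsilon_N)$.
\end{proof}

\end{document}
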